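\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
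\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\wt}{\widetilde}
\newcommand{\ul}{\underline}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theo}{Theorem}
\newtheorem{cor}[theo]{Corollary}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Galois--McKay Conjecture for the Inertia Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite group and every prime $\ell\geq 11$, we show that there is a McKay
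bijection commuting with all Galois automorphisms that fix the $\ell'$-roots of unity.
For these primes, this removes the restriction to automorphisms of $\ell$-power order from
the theorem of Ruhstorfer and Schaeffer Fry, and shows that the number of $\ell$-rational
characters of $\ell'$-degree is determined locally.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, $\ell$ a prime, and $D$ a Sylow $\ell$-subgroup of $G$. By the
McKay conjecture, whose proof was finished by Cabanes and Sp\"ath \cite{CS26}, the groups
$G$ and $\N_G(D)$ have equally many irreducible characters of degree prime to $\ell$. The
Galois refinements of this theorem ask for a bijection
$\Irr_{\ell'}(G)\to\Irr_{\ell'}(\N_G(D))$ that also retains information about character
values. They involve a chain of subgroups
\[
\cH_0\leq\cI\leq\cH_\ell\leq\operatorname{Gal}(\QQ^{\mathrm{ab}}/\QQ).
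\]
Here $\cH_\ell$ is the decomposition group at $\ell$, the inertia group
$\cI\cong\mathbb{Z}_\ell^\times$ consists of all automorphisms fixing every root of unity
of order prime to $\ell$, and $\cH_0$ is the Sylow pro-$\ell$ subgroup of $\cI$. Isaacs and
Navarro \cite{IN02} conjectured compatibility with $\cH_0$, and Navarro \cite{Nav04}
conjectured compatibility with $\cH_\ell$. Ruhstorfer and Schaeffer Fry have proved the
first conjecture for all primes \cite[Thm.~A]{RSF} and the second for $\ell=2$ \cite{RSF2}.

For odd $\ell$, the group $\cH_0$ has index $\ell-1$ in $\cI$ and fixes the $\ell$th roots
of unity. It therefore cannot detect whether a character is $\ell$-rational, that is, fixed
by $\cI$, and it acts trivially on $\Irr_{\ell'}(G)$ whenever $D/D'$ is elementary abelian.
Our main result replaces $\cH_0$ by the whole inertia group.

\begin{theo}\label{thm:main}
Let $\ell\geq 11$ be a prime, $G$ a finite group, and $D\in\Syl_\ell(G)$. Then there is an
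$\cI$-equivariant bijection $\Irr_{\ell'}(G)\to\Irr_{\ell'}(\N_G(D))$.
\end{theo}

The $\ell$-rationality level of a character is the exponent of $\ell$ in its conductor. It
follows from \cite{RSF} that the number of $\ell'$-degree characters of a given level
$e\geq 2$ is determined locally. Theorem \ref{thm:main} separates the two remaining levels.

\begin{cor}\label{cor:level}
Let $\ell\geq 11$ and $e\geq 0$. Then $\Irr_{\ell'}(G)$ and $\Irr_{\ell'}(\N_G(D))$ contain
equally many characters of level $e$. In particular, they contain equally many
$\ell$-rational characters.
\end{cor}

Malle, Mart\'inez and Vallejo \cite[Conj.~B]{MMV} proposed a criterion, in terms of
$\N_G(D)$, for $\Irr_{\ell'}(G)$ to contain no character of level $1$. As explained at the
end of \cite{RSF}, this conjecture is out of reach of $\cH_0$.

\begin{cor}\label{cor:gap}
The Malle--Mart\'inez--Vallejo conjecture on the $\ell$-rationality gap holds for all finite
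groups and all primes $\ell\geq 11$.
\end{cor}

We use the reduction of Navarro, Sp\"ath and Vallejo \cite{NSV20} to an inductive condition
on simple groups. For $\cH_\ell$ and odd $\ell$, that condition is known in defining
characteristic \cite{Ruh21,Joh22} and for the Suzuki and Ree groups \cite{Joh24}. See
\cite{RSST,Ruh26} for recent work on types $\mathrm A$ and $\mathrm C$. The closest earlier
result on $\cI$ itself is that of Brunat and Nath \cite{BN26}, who construct
$\cI$-equivariant bijections for the double covers of the symmetric and alternating groups.
We prove the following, in which the main new case is that of non-defining characteristic.

\begin{theo}\label{thm:simple}
Let $\ell$ be an odd prime dividing the order of a non-abelian simple group $S$. The
inductive Galois--McKay condition holds for $S$ with respect to $\cI$ in each of these cases:
\begin{enumerate}
\item $|\Aut(S)|$ is not divisible by $\ell^2$;
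\item $S=\Alt_n$ with $n\neq 6,7$;
\item $S$ is of Lie type with non-exceptional Schur multiplier, $\ell$ is good for the
underlying algebraic group, and $(S,\ell)\neq({}^3\mathrm D_4(q),3)$.
\end{enumerate}
\end{theo}

We do not obtain Theorem \ref{thm:main} for all finite groups when $\ell\in\{3,5,7\}$. The
simple groups that remain for these primes are described in Section \ref{sec:cor}.

Our proof does not follow the Galois action through the known McKay bijections. Since the
inductive McKay condition holds for all finite groups \cite[Thm.~B]{CS26}, a cancellation
argument disposes of the characters on whose Clifford theory $\cI$ acts trivially. In groups
of Lie type, we show that the other characters come from proper Levi subgroups, by a
Lusztig induction that respects both Clifford theory and the action of $\cI$. The
parametrisation by $\ell$-elements that we use is familiar from block theory
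\cite{GH91,CE04}. Making field automorphisms algebraic by restriction of scalars is an idea
of Digne \cite{Dig99}, applied to inductive conditions by Ruhstorfer \cite{Ruh22}. We also
need an equivariant form of the independence of Lusztig induction from the parabolic
subgroup (compare \cite{BDR17}), which we get by adapting the scalar product computations of
\cite{DL76} and \cite[Ch.~13]{DM91}.

Section \ref{sec:ind} restates the inductive condition as a counting problem, and Section
\ref{sec:gen} provides the tools for solving it. Section \ref{sec:nonlie} deals with the
first two cases of Theorem \ref{thm:simple}. In Section \ref{sec:lie} we parametrise the
relevant characters of groups of Lie type, and in Section \ref{sec:toward} we study their
extensions. Theorems \ref{thm:main} and \ref{thm:simple} are proved in Section
\ref{sec:proof}, and the corollaries in Section \ref{sec:cor}.

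\section{The inductive condition for the inertia group}\label{sec:ind}

From now on $\ell$ is odd. Fix a primitive root $k$ modulo $\ell^2$, and let $\sigma\in\cI$
raise the $\ell$-power roots of unity to the $k$th power. Then $\Sigma:=\langle\sigma\rangle$
is infinite cyclic and dense in $\cI$. We write $\UU=\UU_\ell\times\UU_{\ell'}$ for the group
of roots of unity. Subscripts by characters denote stabilisers.

\begin{definition}\label{def:ind}
Let $G$ be the universal covering group of a non-abelian simple group $S$ of order divisible
by $\ell$, let $D\in\Syl_\ell(G)$, and let $Y\rhd G$ be a finite group inducing all
automorphisms of $G$. Then $S$ satisfies the \emph{inductive $\cI$-condition} if there are a
subgroup $\N_Y(D)\leq H<Y$ and an $(H\times\cI)$-equivariant bijection
$\Irr_{\ell'}(G)\to\Irr_{\ell'}(G\cap H)$ such that the $\cI$-triples of corresponding
characters satisfy the relation $\geq_c$ of \cite[Def.~1.5]{NSV20}.
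\end{definition}

By \cite[Thm.~2.9]{NSV20} the choice of $Y$ is immaterial, so this is \cite[Def.~3.1]{NSV20}
with $\cI$ in place of $\cH_\ell$. The reduction \cite[Thm.~A]{NSV20} applies to any subgroup
of $\cH_\ell$, as recorded in \cite[Sec.~2]{RSF}. It reads as follows.

\begin{theorem}\label{thm:red}
Suppose that every non-abelian simple group of order divisible by $\ell$ involved in a finite
group $G$ satisfies the inductive $\cI$-condition. Then there is an $\cI$-equivariant bijection
$\Irr_{\ell'}(G)\to\Irr_{\ell'}(\N_G(D))$, where $D\in\Syl_\ell(G)$.
\end{theorem}

We express $\geq_c$ through the usual central extensions of Clifford theory. Let $X$ and $C$
be normal subgroups of a finite group $Y$ with $[X,C]=1$, and let $\rho\colon X\to\GL(V)$
afford $\chi\in\Irr(X)$ over $\QQ^{\mathrm{ab}}$. Consider the pairs
$(y,T)\in Y_\chi\times\GL(V)$ with $\det T\in\UU$ and
\begin{equation}\label{eq:int}
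T\rho(x)T^{-1}=\rho(yxy^{-1})\qquad\text{for all }x\in X.
\end{equation}
Modulo the pairs $(x,\rho(x))$, they form a central extension $\hat\Gamma(\chi)$ of $Y_\chi/X$
by $\UU$. It comes with a homomorphism $\iota\colon C\to\hat\Gamma(\chi)$, $c\mapsto(c,1)$. For
$(y,\tau)\in(Y\times\cI)_\chi$ there is a $\tau$-semilinear bijection $T$ satisfying
\eqref{eq:int}, unique up to scalars. Conjugation by $(y,T)$ defines an action of
$(Y\times\cI)_\chi/X$ on $\hat\Gamma(\chi)$.

The projective representations in \cite[Def.~1.5]{NSV20} are sections of these extensions,
and the functions $\mu_a$ there describe the action on a section. So for $C=\C_Y(X)$, the
relation $\geq_c$ says that the two characters have the same stabiliser in $Y/X\times\cI$,
and that there is an equivariant isomorphism between their central extensions which commutes
with $\iota$. We will mostly work with $\Gamma(\chi):=\hat\Gamma(\chi)/\UU_\ell$.

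\begin{definition}\label{def:type}
Let $M\lhd H\leq Y$ with $C\leq H$, and let $\psi\in\Irr(M)$ satisfy $X\cap H_\psi=M$. Form
$\Gamma(\psi)$ inside $H$, and view $B_\psi:=(H\times\Sigma)_\psi/M$ as a subgroup of
$Y/X\times\Sigma$. Two such characters $\psi,\psi'$, possibly of different subgroups, have the
same \emph{type} if $B_\psi=B_{\psi'}$ and there is a $B_\psi$-equivariant isomorphism of
central extensions $\Gamma(\psi)\to\Gamma(\psi')$ commuting with $\iota$. Replacing $\Sigma$
by the trivial group defines the \emph{ordinary type}. For sets of characters, $\cA\sim\cB$
means that there is a type-preserving bijection $\cA\to\cB$.
\end{definition}

Suppose that $Y=XH$ and $M=X\cap H$, and that $\cA\subseteq\Irr(X)$ and $\cB\subseteq\Irr(M)$
are $(H\times\Sigma)$-stable. If $\cA\sim\cB$, then the bijection can be chosen to be
$(H\times\Sigma)$-equivariant. Indeed, two characters of the same type have the same
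stabiliser, so we may match their orbits, remove them, and repeat.

\begin{lemma}\label{lem:crit}
Let $G,Y,D$ be as in Definition \ref{def:ind}, let $\N_Y(D)\leq H<Y$, and put $N=G\cap H$ and
$C=\C_Y(G)$. Assume that $\ell\nmid|Y:G||C|$ or that $N$ has no quotient of order $\ell$. If
$\Irr_{\ell'}(G)\sim\Irr_{\ell'}(N)$, then $S$ satisfies the inductive $\cI$-condition.
\end{lemma}

\begin{proof}
By density it suffices to consider $\Sigma$. The group $\hat\Gamma(\chi)$ is the fibre product
of $\Gamma(\chi)$ and $\hat\Gamma(\chi)/\UU_{\ell'}$. So it is enough to find, for each
$\ell'$-degree character $\chi$ of $G$ or $N$, a $B_\chi$-stable complement to $\UU_\ell$ in
$\hat\Gamma(\chi)/\UU_{\ell'}$ containing $\iota(C)$. Under the first assumption, take the
elements of $\ell'$-order. Under the second, $\det\chi$ has $\ell'$-order, and we take the
kernel of $(y,T)\mapsto(\det T)_\ell$.
\end{proof}

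\section{General results on types}\label{sec:gen}

Keep the notation of Definition \ref{def:type}. For $R\leq Y$ with $X\cap R=M$, put
\[
R^\Delta:=\{(y,h)\in Y\times R\mid Xy=Xh\}.
\]
This group contains $X\times M$ as a normal subgroup with quotient $R/M$. We write
$\Delta C=\{(c,c)\mid c\in C\}$.

\begin{lemma}\label{lem:sylow}
Let $\chi\in\Irr(X)$ and $\psi\in\Irr(M)$ with $B_\chi=B_\psi$. Suppose that for each prime
$r\neq\ell$ there are $R/MC\in\Syl_r(H_\psi/MC)$ and a virtual character $\Theta$ of
$R^\Delta/\Delta C$ such that
\begin{enumerate}
\item $\chi\times\bar\psi$ has multiplicity $\pm1$ in the restriction of $\Theta$ to $X\times M$;
\item $\Theta$ is fixed by each $(h,\tau)\in(H\times\Sigma)_\psi$ with $h\in\N_H(R)$, where $h$
acts diagonally.
\end{enumerate}
Then $\chi$ and $\psi$ have the same type. In particular, this is so if $B_\chi=B_\psi$ and
$\chi=\Ind_M^X\psi$.
\end{lemma}

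\begin{proof}
Put $\xi=\chi\times\bar\psi$ and $\bar R=R/MC$. Every irreducible character of
$R^\Delta/\Delta C$ above $\xi$ has degree $\xi(1)$ times a power of $r$. By (1), there is thus
an extension $\xi_0$ of $\xi$, and the multiplicities $m_\mu=\langle\Theta,\xi_0\mu\rangle$,
for $\mu$ a linear character of $\bar R$, have sum prime to $r$. Let $m'$ be an inverse of this
sum modulo $|\bar R|$. The extension $\hat\xi=\xi_0\prod_\mu\mu^{m_\mu m'}$ does not depend on
$\xi_0$, so it is fixed by the elements in (2).

Let $\mathcal D$ be the fibre product of $\Gamma(\chi)$ and $\Gamma(\psi)$ over $H_\psi/M$,
modulo the diagonal images of $\UU_{\ell'}$ and $C$. By (1), $\chi$ and $\psi$ lie over the
same character of $X\cap C$. Hence $\mathcal D$ is a central extension of $O:=H_\psi/MC$ by
$\UU_{\ell'}$. The group $B:=(H\times\Sigma)_\psi/MC$ acts on $\mathcal D$, with $O$ acting by
conjugation. A $B$-equivariant splitting of $\mathcal D$ pulls back to the graph of the
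isomorphism we want.

As $B/O$ is infinite cyclic, $B=O\rtimes\langle b\rangle$ for some $b$. Then
$\mathcal D\rtimes\langle b\rangle$ is a central extension of $B$ by $\UU_{\ell'}$, and it
suffices to show that its class in $\mathrm H^2(B,\UU_{\ell'})$ vanishes. By the Frattini
argument, some $b_r\in Ob$ normalises $\bar R$. In a representation affording $\hat\xi$, each
element $(h,h)$ acts as the tensor product of an intertwiner for $\chi$ and the contragredient
of one for $\psi$. This gives a splitting of $\mathcal D$ over $\bar R$, which is
$b_r$-equivariant because $b_r$ fixes $\hat\xi$. So the class vanishes on
$\bar R\rtimes\langle b_r\rangle$, and is killed by the index of this subgroup, which is prime
to $r$. This holds for all $r\neq\ell$, and $\UU_{\ell'}$ is uniquely $\ell$-divisible, so the
class is zero.

For the last statement, let $\Theta$ be the permutation character of $R^\Delta$ on $X$, where
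$(y,h)$ acts by $x\mapsto yxh^{-1}$.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $\chi\in\Irr(X)$ and let $\theta$ be a linear character of $X$ of $\ell$-power order. The
restrictions of $\Gamma(\chi)$ and $\Gamma(\theta\chi)$ to $(Y_\theta\cap Y_\chi)/X$ are
isomorphic, compatibly with $\iota$ and the action of $B_\theta\cap B_\chi$.
\end{lemma}

\begin{proof}
An element of $Y\times\Sigma$ fixing $\theta$ and $\chi$ has the same semilinear intertwiners
for $\rho$ as for $\theta\rho$. Moreover, $(x,\rho(x))$ and $(x,\theta(x)\rho(x))$ agree modulo
$\UU_\ell$.
\end{proof}

\begin{definition}
A character $\chi\in\Irr(X)$ is \emph{unramified} in $Y$ if, for each $\ell'$-element
$y\in Y_\chi$ (including $y=1$), it has an $\ell$-rational extension to $X\langle y\rangle$.
\end{definition}

If $\chi$ is unramified, then $B_\chi=Y_\chi/X\times\Sigma$, and $\sigma$ acts on $\Gamma(\chi)$
as multiplication by a homomorphism $Y_\chi/X\to\UU_{\ell'}$. This homomorphism is trivial on
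$\ell'$-elements, hence trivial. So \emph{unramified characters of the same ordinary type have
the same type}.

\begin{lemma}\label{lem:multone}
Let $\chi\in\Irr(X)$ be $\ell$-rational, $y\in Y_\chi$ an $\ell'$-element, and $\Phi$ a virtual
character of $X$ with $\langle\Phi,\chi\rangle=\pm1$. Assume one of the following:
\begin{enumerate}
\item $\Phi$ is the restriction of an $\ell$-rational virtual character $\hat\Phi$ of
$X\langle y\rangle$;
\item $\Phi$ is a $y$-invariant integral combination of $\ell$-projective characters.
\end{enumerate}
Then the extensions of $\chi$ to $X\langle y\rangle$ are $\ell$-rational.
\end{lemma}

\begin{proof}
The automorphism $\sigma$ multiplies all extensions of $\chi$ by one linear character $\mu$ of
$X\langle y\rangle/X$. In case (1), their multiplicities in $\hat\Phi$ are constant on
$\sigma$-orbits and sum to $\pm1$, so $\mu=1$. In case (2), $\Phi$ is an integral combination
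of $\langle y\rangle$-orbit sums of projective indecomposable characters. As
$X\langle y\rangle/X$ is a cyclic $\ell'$-group, each orbit sum is the restriction of a
projective character. Projective characters are $\ell$-rational, so (1) applies.
\end{proof}

We now come to the cancellation argument.

\begin{proposition}\label{prop:cancel}
Let $D\in\Syl_\ell(X)$, $\N_Y(D)\leq H\leq Y$, and $M=X\cap H$. Let $\Lambda$ be a $Y$-stable
$\ell$-group of linear characters of $X$. Let $\cA\subseteq\Irr_{\ell'}(X)$ and
$\cB\subseteq\Irr_{\ell'}(M)$ be $H$-stable sets of unramified characters such that
multiplication is injective on $\Lambda\times\cA$ and on $\Lambda\times\cB$. Assume that
\[
\Irr_{\ell'}(X)\setminus\Lambda\cA\ \sim\ \Irr_{\ell'}(M)\setminus\Lambda\cB.
\]
Then there is a bijection $\cA\to\cB$, $\chi\mapsto\chi'$, such that $\theta\chi$ and
$\theta\chi'$ have the same type for all $\theta\in\Lambda$. In particular,
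$\Irr_{\ell'}(X)\sim\Irr_{\ell'}(M)$.
\end{proposition}

\begin{proof}
By \cite[Thm.~B]{CS26} (see also \cite{Ros23}), for any finite groups $X\lhd Y$ there is an
$\N_Y(D)$-equivariant bijection $\Irr_{\ell'}(X)\to\Irr_{\ell'}(\N_X(D))$ giving centrally
isomorphic character triples. It preserves ordinary types, since a central isomorphism
identifies the analogous extensions by $\mathbb C^\times$, whose torsion subgroups are the
groups $\hat\Gamma$. Apply this to both $X\lhd Y$ and $M\lhd H$. With our assumption, it shows
that $\Lambda\cA$ and $\Lambda\cB$ contain equally many characters of each ordinary type.

Let $XC/X\leq O\leq Y/X$, and let $\mathfrak t$ be an isomorphism class of central extensions
of $O$ by $\UU_{\ell'}$ with a map from $C$. For a set $\mathcal X$ of characters, let
$m_{\mathfrak t}(\mathcal X)$ count the $O$-invariant $\chi\in\mathcal X$ for which
$\Gamma(\chi)$ restricts to $\mathfrak t$. By Lemma \ref{lem:twist} and injectivity,
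\[
|\Lambda^O|\,m_{\mathfrak t}(\cA)=m_{\mathfrak t}(\Lambda\cA)
=m_{\mathfrak t}(\Lambda\cB)=|\Lambda^O|\,m_{\mathfrak t}(\cB).
\]
Hence $m_{\mathfrak t}(\cA)=m_{\mathfrak t}(\cB)$. By descending induction on $|O|$, the sets
$\cA$ and $\cB$ contain equally many characters of each ordinary type. As these characters are
unramified, $\cA\sim\cB$. By Lemma \ref{lem:twist}, any type-preserving bijection has the stated
property.
\end{proof}

\section{Alternating groups and Sylow subgroups of prime order}\label{sec:nonlie}

We first collect the cases in which the inductive condition is known for $\cH_\ell$, and hence
for $\cI$. As usual, $\SL_n(-q)$ and $\GL_n(-q)$ denote unitary groups, and $\eps=\pm1$.

\begin{lemma}\label{lem:known}
The inductive $\cI$-condition holds for simple groups of Lie type in characteristic $\ell$, for
the Suzuki and Ree groups, and for $\operatorname{PSL}_3(\eps q)$ when $\ell=3$ and
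$\eps q\equiv4,7\pmod 9$.
\end{lemma}

\begin{proof}
See \cite{Ruh21,Joh22} for the first family and \cite[Thm.~A]{Joh24} for the others.
\end{proof}

The numerical counterpart of the next result is in \cite{Nav04}, and inductive conditions
without Galois action are verified for cyclic blocks in \cite{KS16}.

\begin{proposition}\label{prop:cyclic}
If $|S|_\ell=|\Aut(S)|_\ell=\ell$, then $S$ satisfies the inductive $\cI$-condition.
\end{proposition}

\begin{proof}
Here $|G|_\ell=\ell$. Let $Y$ be the semidirect product of $G$ with a Hall $\ell'$-subgroup of
$\Aut(G)_D$, so that $\ell\nmid|Y:G||C|$. Put $H=\N_Y(D)$, $N=\N_G(D)$, and
$M=\C_G(D)=D\times M_0$.

We recall the following from \cite{Dad66}. The blocks of $G$ with defect group $D$ correspond to
the $N$-orbits of characters $\zeta\in\Irr(M_0)$. The block of $\zeta$ has $e=|N_\zeta:M|$
non-exceptional characters $\chi_i$, and exceptional characters $\chi_{\lambda\zeta}$ indexed by
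the $N_\zeta$-orbits of $1\neq\lambda\in\Irr(D)$. There are signs $\eps_i,\eps_0$ such that
\[
\chi_i(ux)=\eps_i\sum_{n\in N/N_\zeta}{}^n\zeta(x),\qquad
\chi_{\lambda\zeta}(ux)=\eps_0\sum_{n\in N/M}{}^n(\lambda\zeta)(ux)
\qquad(1\neq u\in D,\ x\in M_0).
\]
If $e=\ell-1$, any vertex of the Brauer tree may be called exceptional. In that case the
stabiliser of the block in $H\times\Sigma$ preserves the sign of $\chi(u)$, which alternates
along edges. So it inverts no edge, and therefore fixes a vertex. We may thus choose the
exceptional vertices so that $\lambda\zeta\mapsto\chi_{\lambda\zeta}$ is
$(H\times\Sigma)$-equivariant. The fibres of this map are the $N$-orbits.

We have $G\cap H_{\lambda\zeta}=M$. Lemma \ref{lem:sylow} shows that $\lambda\zeta$ has the same
type as $\Ind_M^N(\lambda\zeta)$. To compare it with $\chi_{\lambda\zeta}$, let
$MC\leq R\leq H_{\lambda\zeta}$. Then $R=D\times\mathrm O_{\ell'}(R)$, and we view $\lambda$ as
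a character of $R$. With $\pi$ the permutation character of $R^\Delta$ on $G$, put
$\Theta(y,h)=\pi(y,h)(1-\bar\lambda(h))$. The multiplicity of
$\chi_{\lambda\zeta}\times\overline{\lambda\zeta}$ in $\Theta$ is
$\langle\Ind_M^G((\lambda-1)\zeta),\chi_{\lambda\zeta}\rangle=\eps_0$, so Lemma \ref{lem:sylow}
applies again. Thus $\chi_{\lambda\zeta}\mapsto\Ind_M^N(\lambda\zeta)$ preserves types.

The remaining characters of $N$ are those of $N/D$. They are unramified because $H/D$ is an
$\ell'$-group. Each $\chi_i$ is $\ell$-rational by the formula above, and $Y_{\chi_i}$ fixes the
path from $\chi_i$ to the exceptional vertex. The alternating sum of the projective
indecomposable characters along this path contains $\chi_i$ once, so $\chi_i$ is unramified by
Lemma \ref{lem:multone}. Now apply Proposition \ref{prop:cancel} with $\Lambda=1$, and Lemma
\ref{lem:crit}.
\end{proof}

\begin{proposition}\label{prop:alt}
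The simple groups $\Alt_n$ with $n\neq6,7$ satisfy the inductive $\cI$-condition.
\end{proposition}

\begin{proof}
Take $G=2.\Alt_n$, $Y=2.\Sym_n$, $H=\N_Y(D)$, and $N=\N_G(D)$. Then $C=\Z(G)$. Among the
$\ell'$-degree characters above a fixed character of $C$, the following hold:
\begin{enumerate}
\item $G$ and $N$ have equally many that are not $\ell$-rational, and so do $Y$ and $H$;
\item $\sigma$ maps each one of $Y$ or $H$ to itself or to its product with the sign character.
\end{enumerate}
For spin characters, (2) holds for $Y$ by Schur's formulas. The rest follows from
\cite[Thm.~1.1]{BN26}, which gives an $\cI$-equivariant bijection for $Y$ and $H$ compatible with
the sign character, and from its analogue for $G$ and $N$ in the same paper. For characters
trivial on $C$, the claim about $G$ and $N$ follows from Navarro's conjecture for $\Alt_n$
\cite{BN21}. Those of $Y$ and $H$ are all $\ell$-rational, since $H/CD'$ is a direct product of
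groups $\operatorname{AGL}_1(\ell)^i\wr\Sym_{a_i}$; see \cite[Sec.~3]{BN26}.

By (2), an $\ell'$-degree character of $G$ or $N$ that is not unramified is of one of two kinds.
Either it has two $H$-conjugates and $\sigma$ interchanges them, or it is $H$-invariant and
$\sigma$ interchanges its two extensions. As $|Y:G|=2$, the kind and the central character
determine the type. By (1), each kind occurs equally often for $G$ and for $N$. We conclude by
Proposition \ref{prop:cancel} and Lemma \ref{lem:crit}.
\end{proof}

\section{Groups of Lie type at good non-defining primes}\label{sec:lie}

\subsection{Notation}\label{not}

Let $\bG$ be simple and simply connected in characteristic $p\neq\ell$, with a Frobenius
endomorphism $F$ for an $\mathbb F_q$-structure. For an $F$-stable group $\bK$ we write
$K=\bK^F$, and $\bK^*$ denotes a dual group. Assume that $G$ is quasisimple of order divisible
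by $\ell$, and that $\ell$ is good for $\bG$. If $\ell=3$, we exclude ${}^3\mathrm D_4(q)$, and
also $\SL_3(\eps q)$ with $\eps q\equiv4,7\pmod 9$. We call $G$ \emph{special} if
$G=\SL_n(\eps q)$, where $n$ is a power of $\ell$ and $\ell\mid q-\eps$.

Write $F=\gamma F_0^f$, where $\gamma$ is a possibly trivial graph automorphism. Here $F_0$ is
the standard $p$-power map, or its exceptional square root if $\bG$ has one. Take the usual
regular embedding $\bG\leq\wt\bG$, to which $F_0$ and the graph automorphisms extend, with
$\wt\bG=\bG$ in the exceptional case. Let $E\leq\Aut(\wt G)$ be generated by $F_0$ and the graph
automorphisms commuting with $F$. Then $A:=\wt G\rtimes E$ induces all automorphisms of $G$, and
$C:=\C_A(G)=\Z(\wt G)$. In type $\mathrm A_{n-1}$ with $n\geq3$, we take $\wt\bG=\GL_n$ and use
the transpose-inverse map as graph automorphism.

Let $d$ be the order of $q$ modulo $\ell$, and $\bS$ a Sylow $d$-torus of $\bG$. Put
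\[
\bL=\C_\bG(\bS),\qquad N=\N_G(\bS),\qquad H=\N_A(\bS),
\]
and fix an $F$-stable maximal torus $\bT$ of $\bL$. We use the theory of $d$-tori as in
\cite{BMM93} and \cite[Sec.~3.5]{GM20}. In particular, $N/L$ acts on $X_*(\bS)\otimes\QQ$, a
vector space over the $d$th cyclotomic field, as a reflection group without non-zero fixed
vectors. If $G=\SL_n(\eps q)$ and $\ell\mid q-\eps$, we take $\bS$ to be the diagonal torus, and
$N/L=\Sym_n$. For the other classical groups, $N/L$ is a monomial group $G(e,1,m)$ or $G(e,2,m)$
of degree $m$, with $e\mid 2d$.

Let $\cK$ be the set of $F$-stable Levi subgroups $\bK\geq\bL$ of $\bG$ with $\ell\nmid|G:K|$.
For $\bK\in\cK$ put
\[
A_K=\N_A(\bK),\qquad H_K=H\cap A_K,\qquad N_K=N\cap K.
\]
By conjugacy of Sylow $d$-tori, $A_K=KH_K$. Let $\Lambda_K$ be the group of characters of
$K/[\bK,\bK]^F$ of $\ell$-power order, and let $\cE(K,\ell')$ be the union of the rational
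Lusztig series $\cE(K,s)$ with $s$ of $\ell'$-order.

\begin{lemma}\label{lem:struct}
The group $L$ has a unique Sylow $\ell$-subgroup $L_\ell$, and $L_\ell\leq\bS$. For
$\bK\in\cK$, the group $N_K$ contains some $D\in\Syl_\ell(G)$, and $\N_A(D)\leq H$.
\end{lemma}

\begin{proof}
Recall that $\ell\mid\Phi_e(q)$ if and only if $e=d\ell^i$ for some $i\geq0$. Up to a power of
$x$, the order polynomial of $[\bL,\bL]$ is a product of factors $x^a-\omega$ with
$\omega\in\UU_{\ell'}$. It is not divisible by $\Phi_d$, hence not by any $\Phi_{d\ell^i}$. Write
$F=q\phi$ on $X_*(\bT)$, and let $\delta$ be the order of $\gamma$. Then $\phi^{d\delta}$ lies in
the Weyl group and centralises $\bS$. So it lies in the Weyl group of $\bL$ and centralises
$\Z^\circ(\bL)$. As $\ell\nmid d\delta$, no $\Phi_{d\ell^i}$ with $i>0$ divides the order
polynomial of $\Z^\circ(\bL)$. This proves the first claim.

By \cite[Thm.~5.14, Prop.~5.21]{Mal07}, applied to the $F$-simple factors of $[\bK,\bK]$, the
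index $|K:N_K|$ is prime to $\ell$. The same theorem gives $\N_G(D)\leq N$ for
$D\in\Syl_\ell(N)$. Since $A=GH=G\N_H(D)$, we get $\N_A(D)=\N_G(D)\N_H(D)\leq H$.
\end{proof}

The two sets to which we will apply Proposition \ref{prop:cancel} are
\[
\cU(K):=\cE(K,\ell')\cap\Irr_{\ell'}(K)\qquad\text{and}\qquad
\cV(K):=\Irr_{\ell'}(N_K/L_\ell).
\]

\subsection{Restriction of scalars}

Following \cite{Dig99,Ruh22}, put $\ul\bG=\bG^f$ and $\ul F=\kappa F_0$, where
\[
\kappa(g_1,\dots,g_f)=(\gamma(g_f),g_1,\dots,g_{f-1}).
\]
The Steinberg endomorphism $\ul F$ permutes the factors cyclically, and $\ul F^f$ acts on each of
them as $F$. So the first projection identifies $\ul\bG^{\ul F}$ with $G$, compatibly with
duality and Lusztig series. An $F$-stable subgroup $\bK$ corresponds to
$\ul\bK=\prod_{i=0}^{f-1}F_0^i(\bK)$. On fixed points $F_0$ agrees with $\kappa^{-1}$. Hence the
action of $A$ on $G$ extends to an action on $\ul\bG$ by automorphisms of algebraic groups
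commuting with $\ul F$. Lusztig induction will always be computed in the underlined groups.

\subsection{The characters of \texorpdfstring{$\ell'$}{l'}-degree}

View $\theta\in\Irr(L_\ell)$ as a character of $T$ of $\ell$-power order, and let $t\in T^*$ be
the dual element. Since $\ell$ is good, $\C^\circ_{\bK^*}(t)$ is a Levi subgroup
\cite[Prop.~2.1]{GH91}. Let $\bK_\theta$ be the dual Levi subgroup of $\bK$ containing $\bT$.
Derived groups of Levi subgroups of $\bG$ are simply connected, so $\bK_\theta$ is the largest
$F$-stable Levi subgroup $\bM$ between $\bL$ and $\bK$ such that $\theta$ is trivial on
$L_\ell\cap[\bM,\bM]$. In particular, $\theta\mapsto\bK_\theta$ is $H_K$-equivariant and depends
only on $\ker\theta$. The character $\theta$ extends uniquely to a character of
$K_\theta/[\bK_\theta,\bK_\theta]^F$ of $\ell$-power order, again written $\theta$. Put
\[
\cT_K=\{\theta\in\Irr(L_\ell)\mid\bK_\theta\in\cK\}.
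\]

\begin{lemma}\label{lem:conn}
Let $s\in G^*$ be semisimple and centralise a Sylow $\ell$-subgroup of $G^*$.
\begin{enumerate}
\item If $G$ is not special and $s$ is an $\ell$-element, then
$\C_{G^*}(s)\leq\C^\circ_{\bG^*}(s)$.
\item If $G$ is special, then $s$ is trivial or conjugate to the image of a diagonal matrix
$\wt t$ in which each $\ell$th root of unity occurs $n/\ell$ times.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the group $\C_{G^*}(s)/\C^\circ_{\bG^*}(s)^F$ is an $\ell$-group of order dividing
$|\Z(G)|$. As $\ell$ is odd and good, we may assume in both parts that
$G^*=\operatorname{PGL}_n(\eps q)$ with $\ell\mid\gcd(n,q-\eps)$. We may take the Sylow subgroup
to be $T^*_\ell Q$ with $Q\in\Syl_\ell(\Sym_n)$. The centraliser of $T^*_\ell$ is $\bT^*$, so $s$
lifts to a diagonal matrix $\wt s$. Each $w\in\C_{\Sym_n}(s)$ multiplies $\wt s$ by a scalar
$z(w)$, and the image of the homomorphism $z$ is the component group of $\C_{\bG^*}(s)$. Clearly
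$z(w)=1$ if $w$ fixes a point.

In (1), the image of $z$ is an $\ell$-group, so it equals $z(Q)$. As $n$ is not a power of
$\ell$, the group $Q$ is generated by elements with fixed points, so $z(Q)=1$. In (2), we have
$Q=Q_0\wr C_\ell$, and $z$ is trivial on the base group. So $\wt s$ is constant on the $\ell$
blocks, and the ratio between consecutive blocks is a fixed $\ell$th root of unity.
\end{proof}

\begin{proposition}\label{prop:param}
Assume that $G$ is not special, and let $\bK\in\cK$. Then $\cT_K$ consists of the $\theta$ whose
$N_K$-orbit has length prime to $\ell$. For these, $(N_K)_\theta=N_{K_\theta}$ and
$\C_{K^*}(t)=K_\theta^*$. As $\theta$ runs over representatives of the $N_K$-orbits on $\cT_K$,
the characters
\[
\chi_{\theta,\psi}=\pm R_{\bK_\theta}^{\bK}(\theta\psi)\quad(\psi\in\cU(K_\theta)),\qquad
\varphi_{\theta,\eta}=\Ind_{N_{K_\theta}}^{N_K}(\theta\eta)\quad(\eta\in\cV(K_\theta))
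\]
run without repetition over $\Irr_{\ell'}(K)$ and $\Irr_{\ell'}(N_K)$, respectively.
\end{proposition}

\begin{proof}
Duality identifies $N_K/L$ with $\N_{K^*}(\bS^*)/L^*$, where $\bS^*$ is the Sylow $d$-torus of
$\bT^*$, compatibly with $\theta\mapsto t$. If $\theta\in\cT_K$, or if its orbit has
$\ell'$-length, then $t$ centralises a Sylow $\ell$-subgroup of $G^*$. The group
$\bK^*\cap\C^\circ_{\bG^*}(t)$ is connected, so Lemma \ref{lem:conn} gives
$\C_{K^*}(t)=K_\theta^*$. Hence $(N_K)_\theta=N\cap K_\theta$, and by Lemma \ref{lem:struct} the
two conditions on $\theta$ are equivalent. The description of $\Irr_{\ell'}(N_K)$ now follows
from the theorems of Clifford and Gallagher.

Let $\chi\in\Irr_{\ell'}(K)$ lie in $\cE(K,st)$, where $t$ is the $\ell$-part of $st$. By Jordan
decomposition, $t$ centralises a Sylow $\ell$-subgroup of $K^*$. By Lemma \ref{lem:conn}, the
index of $\C^\circ_{\bK^*}(t)^F=\C_{K^*}(t)$ in $K^*$ is prime to $\ell$. As
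$\ell\mid\Phi_d(q)$, this centraliser contains a Sylow $d$-torus. So we may assume that
$t\in L^*_\ell$, and $t$ is dual to some $\theta\in\cT_K$. By conjugacy of Sylow $d$-tori in the
centraliser, $\theta$ is unique up to $N_K$-conjugacy. Finally,
$\psi\mapsto\pm R_{\bK_\theta}^\bK(\theta\psi)$ is a bijection $\cE(K_\theta,s)\to\cE(K,st)$
\cite[Prop.~8.26, Thm.~8.27]{CE04}. It multiplies degrees by the $\ell'$-number
$|K:K_\theta|_{p'}$.
\end{proof}

\section{Extensions of characters in groups of Lie type}\label{sec:toward}

We keep the notation of \S\ref{not}. In \S\S\ref{ss:var}--\ref{ss:glo}, every algebraic group
and $F$ stand for their underlined versions, so that $A$ acts algebraically.

\subsection{Stable parabolic subgroups}\label{ss:var}

\begin{lemma}\label{lem:cochar}
Let $\bK\in\cK$, let $\bM$ be an $F$-stable Levi subgroup of $\bK$, and let
$M\leq R\leq\N_{A_K}(\bM)$ with $\ell\nmid|RC:MC|$. Assume one of the following:
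\begin{enumerate}
\item $\bM=\C_\bK(z)$ for an $\ell$-element $z\in K$ centralised by $R$;
\item $\bM=\bK_\theta$, and $R$ fixes the character $\theta$ of $M$.
\end{enumerate}
Then there is an $R$-invariant cocharacter $\nu$ of $\Z^\circ(\bM)$ with $\C_\bK(\nu)=\bM$.
\end{lemma}

\begin{proof}
The group $R$ acts on $\Z(\bM)$ and on $\bM/[\bM,\bM]$ through an $\ell'$-group $\bar R$. Put
$V=X_*(\Z^\circ(\bM))\otimes\QQ$. It suffices to show that no root $\alpha$ of $\bK$ outside
$\bM$ vanishes on $V^{\bar R}$, for then a generic cocharacter in $V^{\bar R}$ will do.

In case (1), the character $\beta=\sum_{h\in\bar R}h\alpha$ of $\Z(\bM)$ satisfies
$\beta(z)=\alpha(z)^{|\bar R|}\neq1$. It is trivial on $\Z(\bK)$, and
$\Z(\bM)=\Z(\bK)\Z^\circ(\bM)$. So $\beta$ is non-zero on $V$, and hence $\alpha$ is non-zero on
$V^{\bar R}$.

In case (2), composing $\theta$ with the norm map gives an $\bar R$-invariant homomorphism
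$X_*(\bM/[\bM,\bM])\to\UU_\ell$. By the definition of $\bK_\theta$, it is non-trivial on the
image $a$ of $\alpha^\vee$, and so also on $\sum_{h\in\bar R}ha$. Thus this sum is non-zero. The
sum of the squares of the roots of $\bG$ defines a scalar product on $X_*(\bT)\otimes\QQ$ whose
restriction to $V$ is $\bar R$-invariant. The natural isomorphism
$V\to X_*(\bM/[\bM,\bM])\otimes\QQ$ identifies $a$ with the orthogonal projection of
$\alpha^\vee$ to $V$. So $\alpha^\vee$ is not orthogonal to $V^{\bar R}$, as required.
\end{proof}

Assume in addition that $K\cap R=M$. Let $\bP=\bU\bM$ be the parabolic subgroup of $\bK$ defined
by $\nu$, and put
\[
\bX_\nu=\{g\in\bK\mid g^{-1}F(g)\in F(\bU)\}.
\]
As $\bU$ is $R$-stable, the group $R^\Delta\leq A_K\times R$ acts on $\bX_\nu$ by
$(y,h)\cdot g=(yh^{-1})\,{}^hg$. Let $\Theta_\nu$ be its character on
$\sum_i(-1)^i\mathrm H^i_c(\bX_\nu)$. It takes integer values, and its restriction to
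$K\times M$ is $\sum_{\zeta\in\Irr(M)}R_\bM^\bK(\zeta)\times\bar\zeta$.

We will use transitivity in the following form \cite[11.5]{DM91}. Let $\bX_1$ be the analogous
variety for an $F$-stable maximal torus $\bT_1$ in a Borel subgroup $\bB_1$ of $\bM$. Then
multiplication identifies $\bX_\nu\times_M\bX_1$ with the variety for $\bT_1$ in the Borel
subgroup $\bB_1\bU$ of $\bK$.

\subsection{Lusztig induction preserves types}

\begin{theorem}\label{thm:DL}
Assume that $G$ is not special. Let $\bK\in\cK$, $\theta\in\cT_K$, $\bM=\bK_\theta$,
$\psi\in\cU(M)$, and $\eta\in\cV(M)$. Then, relative to $K\lhd A_K$,
\begin{enumerate}
\item $\chi_{\theta,\psi}$ has the same type as $\theta\psi$, the latter taken in $A_K\cap A_M$;
\item $\varphi_{\theta,\eta}$ has the same type as $\theta\eta$, these being taken in $H_K$ and
$H_K\cap H_M$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\zeta=\theta\psi$. The Lusztig series of $\zeta$ determines $\theta\in\Lambda_M$, so an
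element fixing $\zeta$ fixes both $\theta$ and $\psi$. Since $A_K\cap A_M=M(H_K\cap H_M)$ and
$(N_K)_\theta=N_M$, we have $K\cap(A_M)_\zeta=M$. So the type of $\zeta$ is defined, and $B_\zeta$
is the image of $(H_K\times\Sigma)_{\theta,\psi}$.

Let $MC\leq R\leq(A_K\cap A_M)_\zeta$ with $\ell\nmid|R:MC|$. For $\nu$ as in Lemma
\ref{lem:cochar}, let $\Theta_\nu^\zeta$ be the part of $\Theta_\nu$ lying over the character
$\bar\zeta$ of $1\times M$. We claim that, for any two choices $\nu$ and $\nu'$,
\begin{equation}\label{eq:norm}
\langle\Theta_\nu^\zeta,\Theta_{\nu'}^\zeta\rangle_{R^\Delta}=1.
\end{equation}

Granting this, $\Theta_\nu^\zeta$ is independent of $\nu$. The case $R=MC$ shows that
$\chi_{\theta,\psi}$ does not depend on the parabolic subgroup, so
$(\theta,\psi)\mapsto\chi_{\theta,\psi}$ is $(H_K\times\Sigma)$-equivariant. Proposition
\ref{prop:param} then gives $B_{\chi_{\theta,\psi}}=B_\zeta$. If $(h,\tau)$ fixes $\zeta$ and
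$h$ normalises $R$, then $(h,\tau)$ sends $\Theta_\nu^\zeta$ to
$\Theta_{h\nu}^\zeta=\Theta_\nu^\zeta$. Also, $\Delta C$ acts trivially on $\bX_\nu$. Hence (1)
follows from Lemma \ref{lem:sylow}. In (2) the groups $B$ agree by Clifford theory, and the last
statement of that lemma applies.

It remains to prove \eqref{eq:norm}. Let $\bP'=\bU'\bM$ be defined by $\nu'$. The map
$(g_1,g_2)\mapsto(g_1^{-1}F(g_1),g_2^{-1}F(g_2),g_1^{-1}g_2)$ identifies
$K\backslash(\bX_\nu\times\bX_{\nu'})$ with
\[
\bQ=\{(x,x',g)\in F(\bU)\times F(\bU')\times\bK\mid xF(g)=gx'\}.
\]
The group $R_2=\{(h,h')\in R\times R\mid Mh=Mh'\}$ acts on $\bQ$. Let $\Xi$ be the part of its
Lefschetz character lying over $\bar\zeta\times\zeta$. By the K\"unneth formula, the left side
of \eqref{eq:norm} equals $|R|^{-1}\sum_{h\in R}\Xi(h,h)$. We partition $\bQ$ according to the
double coset $\bP g\bP'$.

\emph{Step 1: only $\bP\bP'$ contributes to $\Xi$.} Suppose that $\bar\zeta\times\zeta$ occurs in
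some cohomology group of the piece for $\bP g\bP'$. Choose $(\bT_1,\vartheta)$ such that $\zeta$
occurs in $R_{\bT_1}^\bM(\vartheta)$. The element of $T_1^*$ dual to $\vartheta$ has $\ell$-part
$t$. Consider the analogue of $\bQ$ for the Borel subgroups $\bB_1\bU$ and $\bB_1\bU'$. By
transitivity and the K\"unneth formula, $\bar\vartheta\times\vartheta$ occurs in the cohomology of
one of its Bruhat pieces, indexed by an element $v\in W_\bK(\bT_1)$ with representative in
$\bP g\bP'$.

This piece is open and closed in the corresponding piece for $\wt\bK=\bK\Z(\wt\bG)$. So some
extension $\bar\vartheta_1\times\vartheta_2$ of $\bar\vartheta\times\vartheta$ to
$\wt T_1\times\wt T_1$ occurs in the cohomology of the latter. By \cite[Lem.~6.7]{DL76}, the main
step in the proof of the disjointness theorem, the elements of $\wt T_1^*$ dual to $\vartheta_1$
and $\vartheta_2$ are then conjugate by $F(v)$. Their $\ell$-parts are $F$-fixed lifts of $t$.
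Hence $F(v)$ centralises $t$, and it multiplies such a lift by an $F$-fixed central element. Its
class in the component group of $\C_{\bK^*}(t)$ is therefore $F$-fixed, and so trivial, because
$\C_{K^*}(t)=M^*$. Thus $v\in W_\bM(\bT_1)$ and $\bP g\bP'=\bP\bP'$.

\emph{Step 2: the piece for $\bP\bP'$.} Write $g=umu'$, and replace $x$ and $x'$ by $xF(u)$ and
$x'F(u')^{-1}$. We obtain the affine variety
\[
\bQ_1=\{(x,x',u,m,u')\in F(\bU)\times F(\bU')\times\bU\times\bM\times\bU'\mid xF(m)=umu'x'\}.
\]
It maps $R_2$-equivariantly onto the piece, with fibres isomorphic to the affine space
$\bU\cap\bU'$, so it has the same Lefschetz character. Here $(h,h)$ acts through $h$ on all five
coordinates. An element $(m_1,m_2)\in M\times M$ conjugates $x,u$ by $m_1$ and $x',u'$ by $m_2$,
and sends $m$ to $m_1mm_2^{-1}$.

The image of $\nu$ is central in $\bM$ and fixed pointwise by $R$. So it acts on $\bQ_1$ by
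simultaneous conjugation, commuting with $R_2$. Since $\C_\bK(\nu)=\bM$, its fixed points are the
tuples $(1,1,1,m,1)$ with $m\in M$. Lefschetz numbers do not change on passing to the fixed
points of a commuting torus \cite[10.15]{DM91}. Hence the Lefschetz character of $\bQ_1$ is the
permutation character of $R_2$ on $M$.

By the two steps, $\Xi$ is afforded by one simple factor of the algebra $\mathbb CM$, on which
$(h,h)$ acts by conjugation. The fixed space of $R$ is the centre of this factor, which is
one-dimensional. This proves \eqref{eq:norm}.
\end{proof}

\subsection{Global unramified characters}\label{ss:glo}

The next proof is a variant of the Curtis-type formula for disconnected groups in \cite{DM94}.

\begin{proposition}\label{prop:glo}
For $\bK\in\cK$, every $\psi\in\cE(K,\ell')$ is unramified in $A_K$.
\end{proposition}

\begin{proof}
Let $\hat\psi$, afforded by $V$, extend $\psi$ to $\hat K=K\langle y_0\rangle$, where $y_0$ is an
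$\ell'$-element. Take an element $zx\in\hat K$ with $\ell$-part $z$ and $\ell'$-part $x$. Then
$z\in K$, and we must show that $\hat\psi(z^kx)=\hat\psi(zx)$.

The group $\bM=\C_\bK(z)$ is connected, as $[\bK,\bK]$ is simply connected, and it is a Levi
subgroup, as $\ell$ is good. Apply Lemma \ref{lem:cochar}(1) to $R=M\langle x\rangle$. The function
\[
\beta(h)=\frac1{|K|}\sum_{y\in Kh}\Theta_\nu(y,h)\hat\psi(y)\qquad(h\in R)
\]
is the character of $R$ on $\sum_i(-1)^i(\mathrm H^i_c(\bX_\nu)\otimes V)^K$. By transitivity and
the disjointness theorem \cite[Thm.~6.2]{DL76}, all $M$-constituents of these modules lie in
$\cE(M,\ell')$. The central $\ell$-element $z$ of $M$ therefore acts trivially on them, and
$\beta(z^kx)=\beta(zx)$.

Let $h\in\{zx,z^kx\}$ and $y\in Kh$. If $g\in\bX_\nu$ is fixed by the $p'$-part of $(y,h)$, then
$g^{-1}F(g)$ is centralised by $z$. So $g^{-1}F(g)\in F(\bU)\cap\bM=1$, that is, $g\in K$. By the
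fixed point formula \cite[Thm.~3.2]{DL76}, we get
$\Theta_\nu(y,h)=|\{g\in K\mid y=ghg^{-1}\}|$. Hence $\beta(h)=\hat\psi(h)$, and the result follows.
\end{proof}

\subsection{Local unramified characters}

We return to the groups without underlines.

\begin{proposition}\label{prop:loc}
For $\bK\in\cK$, every irreducible character of $N_K$ that is trivial on $L_\ell$ is unramified
in $H_K$.
\end{proposition}

\begin{proof}
Let $w\in N_K/L_\ell$ be an $\ell$-element commuting with an $\ell'$-element $x\in H_K/L_\ell$.
We show that $w$ and $w^k$ are conjugate by an element of $N_K/L_\ell$ that commutes with $x$. It
then follows that all characters of $N_K\langle y\rangle/L_\ell$ are $\ell$-rational, for every
$\ell'$-element $y\in H_K$.

The Levi subgroup $\bJ=\C_\bK(\C_\bS(w)^\circ)$ is $F$-stable and $x$-stable, and it contains
$\bL$ and the preimages of $w$. Let $\bJ_1,\dots,\bJ_r$ be those $F$-simple direct factors of
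$[\bJ,\bJ]$ whose Sylow $d$-torus $\bS_i\leq\bS$ is non-trivial. Put $N_i=\N_{J_i}(\bS_i)$ and
$W_i=N_i/(N_i\cap L)$. Then $(N\cap J)/L=\prod_iW_i$. By the choice of $\bJ$, the component
$w_i\in W_i$ of $w$ has no non-zero fixed vector on $X_*(\bS_i)$.

Now $J_i$ comes from a simple algebraic group over some $\mathbb F_{q_i}$, and $W_i$ is the
reflection group attached to a Sylow $d_i$-torus of that group, where $d_i$ is the order of $q_i$
modulo $\ell$. An $\ell$-element of $G(e,1,m)$ with $\ell\nmid e$ is conjugate to a permutation
matrix, so it has a non-zero fixed vector. This excludes the monomial groups of \S\ref{not}.

Suppose that $J_i$ is of exceptional type, including ${}^3\mathrm D_4$. Then $\ell\geq5$ is good
and divides the order of the Weyl group. So $\ell=5$ in type $\mathrm E_6$ or $\mathrm E_7$, or
$\ell=7$ in type $\mathrm E_7$ or $\mathrm E_8$. The absence of fixed vectors forces
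$(\ell-1)\deg\Phi_{d_i}$ to divide the dimension of the Sylow $d_i$-torus, whence $d_i\leq2$. But
then either that torus is maximal, and its dimension is not divisible by $\ell-1$, or
$W_i=W(\mathrm F_4)$ is an $\ell'$-group. Both are impossible.

So $J_i=\SL_{m_i}(\eps_iq_i)$ with $\ell\mid q_i-\eps_i$, and $w_i$ is an $m_i$-cycle in
$W_i=\Sym_{m_i}$. In particular, $m_i$ is a power of $\ell$.

Let $\bar N$ be the image of $\prod_iN_i$ in $(N\cap J)/L_\ell$. It is $x$-stable and normal of
$\ell'$-index, so it contains $w$. It is an extension of $\prod_i\Sym_{m_i}$ by the $\ell'$-part of
the product of the diagonal tori. The images of $w$ and $w^k$ in $\prod_i\Sym_{m_i}$ are
conjugate, so $w$ and $w^k$ are conjugate in $\bar N$ by Sylow's theorem. The centralisers of an
$m_i$-cycle in $\Sym_{m_i}$ and in the diagonal torus of $\SL_{m_i}$ are $\ell$-groups. Hence
$\C_{\bar N}(w)$ is an $\ell$-group. The elements of $\bar N$ conjugating $w$ to $w^k$ form an
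$x$-stable coset of this group, and Glauberman's lemma \cite[Lem.~13.8]{Isa} provides one fixed
by $x$.
\end{proof}

\begin{corollary}\label{cor:perfect}
The group $N$ has no quotient of order $\ell$.
\end{corollary}

\begin{proof}
The characters of $N/L_\ell$ are $\ell$-rational by Proposition \ref{prop:loc}, so it suffices to
show that an $N$-invariant $\theta\in\Irr(L_\ell)$ is trivial. If $G$ is special, then $L_\ell$ is
generated by elements inverted by transpositions. Otherwise, Proposition \ref{prop:param} gives
$N\leq\bM:=\bG_\theta$, so $N$ centralises the image of $\bS$ in $\bM/[\bM,\bM]$. As $N$ has no
non-zero fixed vector on $X_*(\bS)$, this image is trivial. Thus
$L_\ell\leq\bS\leq[\bM,\bM]$ and $\theta=1$.
\end{proof}

\section{Induction over Levi subgroups}\label{sec:proof}

\subsection{The special case}

Here we borrow the use of generalised Gelfand--Graev characters from \cite{CS17}, and the
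argument with the graph automorphism from the treatment of $\mathrm E_6$ in \cite{RSF}.

\begin{proposition}\label{prop:special}
If $G$ is special, then all characters in $\Irr_{\ell'}(G)$ and $\Irr_{\ell'}(N)$ are unramified,
in $A$ and $H$ respectively.
\end{proposition}

\begin{proof}
We have $H=\wt N\rtimes E$, where $\wt N=\wt T\rtimes\Sym_n$ and $E$ centralises $\Sym_n$. Let
$(X,\wt X)$ be $(G,\wt G)$ or $(N,\wt N)$, and let $\chi\in\Irr_{\ell'}(X)$. Unipotent characters
of $G$ and characters of $N/T$ are covered by Propositions \ref{prop:glo} and \ref{prop:loc}. By
Lemma \ref{lem:conn}(2) and its proof, any other $\chi$ lies below some $\wt\chi\in\Irr(\wt X)$
which belongs to $\cE(\wt G,\wt t)$, respectively lies over the character of $\wt T$ dual to
$\wt t$.

In both cases $\wt\chi$ is labelled by partitions $\lambda_\omega$ of $m=n/\ell$, one for each
$\ell$th root of unity $\omega$. Its degree is divisible by
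$|\GL_n(\eps q):\GL_m(\eps q)^\ell|_{p'}$, respectively by $|\Sym_n:\Sym_m^\ell|$, and so by
$\ell$. Hence $\wt\chi$ is reducible on $X$, and is fixed under multiplication by a non-trivial
character of the cyclic group $\wt X/X$. Such a character has order $\ell$ and permutes the
$\lambda_\omega$ cyclically. So all $\lambda_\omega$ equal one partition $\lambda$, and $\wt\chi$
restricts to a sum of $\ell$ distinct characters of $X$. Since $E\times\Sigma$ acts by permuting
the $\omega$, it fixes $\wt\chi$.

The group $\wt X/\wt X_\chi\cong C_\ell$ permutes the $\ell$ constituents regularly. The
transpose-inverse map inverts this group, so it fixes exactly one constituent. As $\sigma$ commutes
with both actions, it fixes that constituent, and then all of them. Thus $\chi$ is
$\ell$-rational. By Lemma \ref{lem:multone}(1), applied to the restriction of $\wt\chi$, it now
suffices to show that $\wt\chi$ has an $\ell$-rational extension to $\wt X\langle y\rangle$ for
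each $\ell'$-element $y\in E$.

If $X=G$, then by Kawanaka's theorem $\wt\chi$ has multiplicity one in a generalised
Gelfand--Graev character of $\wt G$; see \cite[Sec.~4]{CS17}. That character is $E$-invariant and
induced from a $p$-subgroup, so Lemma \ref{lem:multone}(2) applies. If $X=N$, then $\wt\chi$
restricts to $\Sym_n$ as $\Ind_{\Sym_m^\ell}^{\Sym_n}(\xi_\lambda\times\dots\times\xi_\lambda)$,
where $\xi_\lambda$ is the character labelled by $\lambda$. By the Littlewood--Richardson rule,
this contains $\xi_\mu$ exactly once for $\mu=(\ell\lambda_1,\ell\lambda_2,\dots)$. So Lemma
\ref{lem:multone}(1) applies with
$\hat\Phi=\Ind_{\Sym_n\times\langle y\rangle}^{\wt N\langle y\rangle}(\xi_\mu\times1)$.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{thm:lie}
In the situation of \S\ref{not}, we have $\Irr_{\ell'}(G)\sim\Irr_{\ell'}(N)$.
\end{theorem}

\begin{proof}
If $G$ is special, combine Propositions \ref{prop:special} and \ref{prop:cancel}. Otherwise we
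prove the following for all $\bK\in\cK$, by induction on $\dim\bK$:
\begin{quote}
Relative to $K\lhd A_K$, we have $\Irr_{\ell'}(K)\sim\Irr_{\ell'}(N_K)$, and there is a bijection
$\cU(K)\to\cV(K)$, $\psi\mapsto\psi'$, such that $\theta\psi$ and $\theta\psi'$ have the same type
for all $\theta\in\Lambda_K$.
\end{quote}
Let $\theta\in\cT_K$ with $\bM:=\bK_\theta\neq\bK$, and take the bijection $\cU(M)\to\cV(M)$ given
by induction. Then $\theta\psi$ and $\theta\psi'$ have the same type relative to $M\lhd A_M$.
Restricting to $A_K\cap A_M$ and mapping to $A_K/K$, we see that they have the same type relative
to $K\lhd A_K$. By Theorem \ref{thm:DL}, so do $\chi_{\theta,\psi}$ and $\varphi_{\theta,\psi'}$.

The $\theta$ with $\bK_\theta=\bK$ are the elements of $\Lambda_K$. So Proposition
\ref{prop:param} shows that multiplication is injective on $\Lambda_K\times\cU(K)$ and
$\Lambda_K\times\cV(K)$, and that
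\[
\Irr_{\ell'}(K)\setminus\Lambda_K\,\cU(K)\ \sim\ \Irr_{\ell'}(N_K)\setminus\Lambda_K\cV(K).
\]
The characters in $\cU(K)$ and $\cV(K)$ are unramified by Propositions \ref{prop:glo} and
\ref{prop:loc}. By Lemma \ref{lem:struct}, we may apply Proposition \ref{prop:cancel} to
$K\lhd A_K$ and $H_K$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Cases (1) and (2) are Propositions \ref{prop:cyclic} and \ref{prop:alt}. In case (3), Lemma
\ref{lem:known} allows us to assume that the universal covering group of $S$ is a group $G$ as in
\S\ref{not}. Then Theorem \ref{thm:lie} and Corollary \ref{cor:perfect} verify the hypotheses of
Lemma \ref{lem:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We check the hypothesis of Theorem \ref{thm:red} for a non-abelian simple group $S$ of order
divisible by $\ell$. A prime $\ell\geq11$ is good for every root system. By the classification of
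finite simple groups and Theorem \ref{thm:simple}, we may assume that $S$ is sporadic, is the Tits
group, or has an exceptional Schur multiplier. The outer automorphism groups of these groups are
$\{2,3\}$-groups, and $\ell^2\nmid|S|$ unless $S=J_4$ and $\ell=11$, or $S$ is the Monster and
$\ell\in\{11,13\}$ \cite{Atlas}. So Theorem \ref{thm:simple}(1) applies except in these three cases.

Both $J_4$ and the Monster have trivial Schur multiplier and trivial outer automorphism group. For
such a group the inductive $\cI$-condition only requires an $\cI$-equivariant bijection
$\Irr_{\ell'}(S)\to\Irr_{\ell'}(\N_S(D))$. Navarro's conjecture holds for the sporadic simple
groups \cite{Nav04}, so each element of $\cI$ fixes equally many characters in the two sets. As
$\cI$ acts through a cyclic group, the bijection exists.
\end{proof}

\section{Corollaries \ref{cor:level} and \ref{cor:gap} and the small primes}\label{sec:cor}

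The level of a character is determined by its stabiliser in $\cI$, so Corollary \ref{cor:level}
follows from Theorem \ref{thm:main}. In particular, $\Irr_{\ell'}(G)$ contains a character of level
$1$ if and only if $\Irr_{\ell'}(\N_G(D))$ does. The criterion in \cite[Conj.~B]{MMV} depends only
on $\N_G(D)$, and that conjecture is proved in \cite[Sec.~5]{MMV} for groups with a normal Sylow
$\ell$-subgroup. This gives Corollary \ref{cor:gap}.

For $\ell\in\{3,5,7\}$, Theorem \ref{thm:red} yields the same conclusions for every finite group
whose non-abelian simple sections of order divisible by $\ell$ are covered by Theorem
\ref{thm:simple}, by Lemma \ref{lem:known}, or by the argument given for the Monster. When
$\ell=7$, the simple groups not treated here are $He$, $O'N$, $Co_1$, $Fi_{24}'$, the Baby
Monster, $\mathrm F_4(2)$ and ${}^2\mathrm E_6(2)$. When $\ell=5$, they are the groups
$\mathrm E_8(q)$ with $5\nmid q$, and finitely many others. When $\ell=3$, all but finitely many
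are of exceptional Lie type.

\end{document}
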